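\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\G}{\mathbf{\Gamma}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\me}{\mathsf{e}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\CT}{\mathrm{CT}}
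\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\numberwithin{equation}{section}
\begin{document}

\title{Finite dimensional representations of wreath product\\ symplectic reflection algebras and canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we classify the irreducible finite dimensional representations of the symplectic reflection algebra $H=H_{1,k,c}(\G_N)$ of \cite{EG}, where $\G_N=S_N\ltimes\Gamma^N$ and $\Gamma\subset SL(2,\C)$ is a finite subgroup. We also compute their characters as $\G_N$-modules, and hence their dimensions. The result covers all $\Gamma$, all $N$ and all parameters $(k,c)$.

For $N=1$ the problem was solved by Crawley-Boevey and Holland \cite{CBH}, and the case $k=0$ follows by Clifford theory. For $k\neq0$, Etingof and Montarani \cite{EM} showed that certain modules $W\otimes Y^{\otimes N}$, with $W$ of rectangular shape, deform along a hyperplane and remain irreducible on an unspecified open part of it. Montarani \cite{M1} extended this to induced modules, and Gan \cite{G} used reflection functors to find all the irreducible modules that deform away from $k=0$. Etingof \cite{E} conjectured a formula for the \emph{number} of irreducible finite dimensional modules at any parameter. It was proved by Shan and Vasserot \cite{SV} for cyclic $\Gamma$, and by Bezrukavnikov and Losev \cite{BL} in general. For cyclic $\Gamma$ the characters are also known, by means of category $\mathcal O$ (\cite{RSVV,Lo,W}). For non-cyclic $\Gamma$ there is no category $\mathcal O$, and to our knowledge the dimensions of the modules counted in \cite{BL} were not known.

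We attach to $(k,c)$ a Kac--Moody algebra $\ga$, which acts by vertex operators on a sum of copies of the space $\bigoplus_NK_0(\G_N)\otimes\C$. Our main theorem says that the irreducible characters of $H$ are, up to sign, the vectors obtained by applying Lusztig's canonical basis of $U^+(\ga)$ to the vacuum vectors. The modules of \cite{EM} come from divided powers of a single root vector. As an application we describe their irreducibility locus by explicit linear conditions, for all but finitely many $k$.

The modules are constructed with Montarani's functor \cite{M2} from $D$-modules on spaces of quiver representations, which generalizes a functor of \cite{CEE}. We show that it takes simple objects to simple objects or to zero, apply it to twisted versions of Lusztig's sheaves \cite{Lu}, and compute the characters. The theorem of \cite{BL} is used once, to show that no module is missed. The algebra $\ga$ is a variant of the one introduced in \cite{E}. The passage from twisted sheaves to integral roots is analogous to endoscopy for Hecke categories \cite{LY}. Vertex operators were related to wreath products in \cite{FJW}.

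\section{Preliminaries}

\subsection{The algebra and its quiver}

Let $x,y$ be a symplectic basis of $(\C^2,\omega)$. We normalize the parameters as in \cite{EM}. Thus $H$ is the quotient of $\G_N\ltimes T((\C^2)^{\oplus N})$ by the relations
\begin{align*}
[x_i,y_i]&=1+\frac k2\sum_{j\ne i}\sum_{\gamma\in\Gamma}s_{ij}\gamma_i\gamma_j^{-1}+\sum_{\gamma\neq1}c_\gamma\gamma_i,\\
[u_i,u'_j]&=-\frac k2\sum_{\gamma\in\Gamma}\omega(\gamma u,u')s_{ij}\gamma_i\gamma_j^{-1}\qquad(u,u'\in\C^2,\ i\ne j).
\end{align*}
If $\Gamma=1$, then $H$ contains a Weyl algebra and has no finite dimensional modules. So we assume $\Gamma\ne1$, $N\geq2$ and $k\neq0$. Twisting by the sign character of $S_N$ identifies the algebras with parameters $k$ and $-k$. We may therefore assume, and do unless stated otherwise, that
$$k\notin\Q_{\ge0}.$$

Let $\chi_i$, $i\in I$, be the irreducible characters of $\Gamma$, with $\chi_0$ trivial, and put $\delta_i=\chi_i(1)$. Let $Q$ be the McKay graph with some orientation, and $\overline Q$ its double. On $\Z^I$, with basis $\epsilon_i$, we have the forms
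$$\langle\alpha,\beta\rangle=\sum_{i}\alpha_i\beta_i-\sum_{a\in Q}\alpha_{t(a)}\beta_{h(a)},\qquad(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle .$$
The real roots are the vectors with $(\beta,\beta)=2$, and the imaginary roots are the nonzero multiples of $\delta$. Define $\mu\in\C^I$ by
$$\mu_i=\frac{2}{k|\Gamma|}\Big(\delta_i+\sum_{\gamma\ne1}c_\gamma\chi_i(\gamma)\Big),\qquad\text{so that}\qquad\mu\cdot\delta=\frac2k .$$

By \cite[Theorem 3.5.2]{GG}, after rescaling the arrows, $H$ is Morita equivalent to the following algebra $A_N(\mu)$. It is generated by $S_N\ltimes(\bigoplus_i\C e_i)^{\otimes N}$ and by copies $a_\ell$, $1\le\ell\le N$, of the arrows of $\overline Q$. Put $w=\sum_{a\in Q}[a,a^*]$ and view $\mu$ as $\sum\mu_ie_i$. Besides the smash product and path algebra relations, one imposes
\begin{equation}\label{rel}
w_\ell=\mu_\ell+\sum_{\ell'\neq\ell}\sum_i(e_i)_\ell(e_i)_{\ell'}s_{\ell\ell'},\qquad
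[a^*_\ell,a_{\ell'}]=(e_{t(a)})_\ell(e_{h(a)})_{\ell'}s_{\ell\ell'}
\end{equation}
for $a\in Q$ and $\ell\ne\ell'$. All other pairs of arrows in different positions commute.

Let $\cF=\bigoplus_n\cF_n$ be the ring of symmetric functions in alphabets $X_i$, $i\in I$. We identify $K_0(\G_N)\otimes\C$ with $\cF_N$, sending the irreducible module labelled by the multipartition $(\rho_i)$ to $\prod_is_{\rho_i}(X_i)$. The class of a module $M$ is denoted by $\ch M$. Its dimension is $N!$ times the value of $\ch M$ at $p_1(X_i)=\delta_i$, $p_n(X_i)=0$ for $n>1$. In terms of the corresponding $A_N(\mu)$-module $M'$, the character records the spaces $(e_{i_1}\otimes\dots\otimes e_{i_N})M'$ as modules over Young subgroups.

\subsection{Integral roots and the canonical basis}

Call a root $\beta$ \emph{integral} if $\mu\cdot\beta\in\Z$. Let $\Delta$ be the set of integral real roots. Let $\Pi\subset\Delta^+$ consist of those that are not sums of two or more positive integral roots, real or imaginary.

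\begin{lem}\label{roots}
(i) $\Pi$ is finite, and $(\beta,\gamma)\le0$ for distinct $\beta,\gamma\in\Pi$.

(ii) For $\beta\in\Pi$, the reflection $s_\beta$ permutes $\Delta^+\setminus\{\beta\}$. Each $\gamma\in\Delta^+$ has $(\gamma,\beta)>0$ for some $\beta\in\Pi$, and is conjugate to an element of $\Pi$ under these reflections.

(iii) For $\beta\in\Pi$, the only decomposition of $r\beta$ into positive integral roots is $\beta+\dots+\beta$.
\end{lem}

\begin{proof}
If distinct $\beta,\gamma\in\Delta^+$ have $(\beta,\gamma)>0$, then $\gamma-\beta$ is an integral root, and it is positive when $\beta\in\Pi$. This gives (i), since elements of $\Pi$ are then distinct modulo $\delta$. It also gives $s_\beta\gamma>0$ if $(\beta,\gamma)=1$. If $(\beta,\gamma)=2$, then $\gamma=\beta+j\delta$ with $j>0$, and $s_\beta\gamma=j\delta-\beta$ is positive because otherwise $\beta=(\beta-j\delta)+j\delta$ would decompose.

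Suppose $\Delta\neq\emptyset$. Translating an element of $\Delta$ by multiples of a positive integral root $j\delta$, we see that $j\delta$ is a sum of two elements of $\Delta^+$. Hence all positive integral roots lie in $\N\Pi$. The rest of (ii) follows from $(\gamma,\gamma)>0$ and induction on the height. For (iii), a different decomposition would express a positive multiple of $\beta$ as an element of $\N(\Pi\setminus\{\beta\})$. Pairing with $\beta$ contradicts (i).
\end{proof}

Let $\ga$ be the derived Kac--Moody algebra with Cartan matrix $((\beta,\gamma))_{\beta,\gamma\in\Pi}$ and generators $E_\beta,F_\beta,H_\beta$. It is a sum of algebras of finite or affine type. Let $U^+$ be generated by the $E_\beta$. The \emph{degree} of a monomial $E_\bi=E_{\beta_1}\cdots E_{\beta_r}$, where $\bi=(\beta_1,\dots,\beta_r)$, is $\sum\beta_s\in\N^I$.

We recall the canonical basis from \cite[Chapters 1 and 14]{Lu}, writing $q$ for Lusztig's $v^{-1}$. The free $\Q(q)$-algebra on $\theta_\beta$, $\beta\in\Pi$, has the bilinear form
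\begin{equation}\label{form}
(\theta_\bi,\theta_\bj)=(1-q^2)^{-r}\sum_{g\in S_r,\ g\bi=\bj}q^{-\sum(\beta_s,\beta_{s'})},
\end{equation}
where the inner sum is over the inversions $s<s'$ of $g$. Let $\mathbf f$ be the quotient by the radical. The canonical basis $\B$ of $\mathbf f$ lies in the $\Z[q^{\pm1}]$-algebra generated by the divided powers $\theta_\beta^{(r)}$, and contains these divided powers. Its elements are fixed by the bar involution ($q\mapsto q^{-1}$, $\theta_\beta\mapsto\theta_\beta$) and satisfy $(b,b)\in1+q\Z[[q]]$. At $q=1$ it gives a basis of $U^+$, also denoted by $\B$.

For $\Lambda:\Pi\to\N$, let $V(\Lambda)$ be the irreducible $\ga$-module with a lowest weight vector $u$ of weight $-\Lambda$. Put $\B(\Lambda)=\{b\in\B:bu\ne0\}$. The vectors $bu$, $b\in\B(\Lambda)$, form the canonical basis of $V(\Lambda)$ (\cite[14.4.11]{Lu}). The divided powers of $E_\beta$ and $F_\beta$ act on this basis by matrices with entries in $\N$ (\cite[22.1.7]{Lu}; see \cite{KK,VV} for all symmetric Cartan matrices).

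\subsection{Vertex operators}

For $\beta\in\Z^I$ and $n>0$, put $p_n(\beta)=\sum_i\beta_ip_n(X_i)$. Let $\partial_{\beta,n}$ be the derivation of $\cF$ sending $p_{n'}(\gamma)$ to $\delta_{nn'}(\beta,\gamma)$. Let $\FF=\bigoplus_{x\in\Z^I}\cF\otimes e^x$, and identify $\cF$ with $\cF\otimes e^0$. For every $\beta\in\Delta$, let $E_\beta$ be the coefficient of $z^{-1}$ in the operator
$$f\otimes e^x\mapsto(-1)^{\langle\beta,x\rangle}z^{\mu\cdot\beta+(\beta,x)}\exp\Big(\sum_n\frac{p_n(\beta)z^n}{n}\Big)\exp\Big(-\sum_n\partial_{\beta,n}z^{-n}\Big)f\otimes e^{x+\beta}.$$
Put $F_\beta=-E_{-\beta}$, and let $H_\beta$ act on $\cF\otimes e^x$ by $\mu\cdot\beta+(\beta,x)$. The usual operator product computation \cite{FK} gives $[E_\beta,F_\beta]=H_\beta$. It also gives $[E_\beta,E_\gamma]=0$ if $(\beta,\gamma)\geq0$, and $[E_\beta,E_\gamma]=\pm E_{\beta+\gamma}$ if $(\beta,\gamma)=-1$. Moreover
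\begin{equation}\label{deg}
E_\beta(\cF_n\otimes e^x)\subset\cF_{n-1-\mu\cdot\beta-(\beta,x)}\otimes e^{x+\beta}.
\end{equation}
So these operators are locally nilpotent, which forces the Serre relations. Thus $\FF$ is an integrable $\ga$-module.

For $\beta_1,\dots,\beta_r\in\Delta$ with sum $v$, normal ordering gives
\begin{equation}\label{mon}
E_{\beta_1}\cdots E_{\beta_r}(1\otimes e^{-v})=(-1)^{\langle v,v\rangle+p(\bi)}\,\Phi_\bi,\qquad p(\bi)=\sum_{s<s'}\langle\beta_s,\beta_{s'}\rangle,
\end{equation}
where
$$\Phi_\bi=\CT\Big[\prod_sz_s^{\mu\cdot\beta_s-1-\sum_{s'<s}(\beta_s,\beta_{s'})}\prod_{s<s'}\Big(1-\frac{z_{s'}}{z_s}\Big)^{(\beta_s,\beta_{s'})}\exp\sum_{s,n}\frac{p_n(\beta_s)z_s^n}{n}\Big].$$
Here $\CT$ is the constant term, and the binomials are expanded in nonnegative powers of $z_{s'}/z_s$. The symmetric function $\Phi_\bi$ has degree $\langle v,v\rangle-\mu\cdot v$.

For $v\in\Z^I$ and $\beta\in\Pi$, put $\Lambda_v(\beta)=(v,\beta)-\mu\cdot\beta$. Call $v$ \emph{dominant} if $\Lambda_v(\beta)\ge0$ for all $\beta\in\Pi$.

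\begin{lem}\label{direct}
The vectors $1\otimes e^{-v}$ with $v$ dominant generate a submodule $\VV\subset\FF$ isomorphic to $\bigoplus_vV(\Lambda_v)$.
\end{lem}

\begin{proof}
By (\ref{deg}), $1\otimes e^{-v}$ is a lowest weight vector of weight $-\Lambda_v$. Since $\FF$ is integrable, we get a map $\bigoplus V(\Lambda_v)\to\FF$ (\cite[Corollary 10.4]{K}). A nonzero kernel would contain a nonzero vector killed by all $F_\beta$. Such a vector is a combination of the lowest weight vectors, and their images are linearly independent.
\end{proof}

\section{The main theorem}

\begin{defi}
An element $b\in\B$ of degree $v$ is \emph{admissible} if $\langle v,v\rangle-\mu\cdot v=N$, the vector $v$ is dominant, and $b\in\B(\Lambda_v)$.
\end{defi}

\begin{thm}\label{main}
(i) For every admissible $b$ of degree $v$, the algebra $H_{1,k,c}(\G_N)$ has an irreducible finite dimensional representation $M_b$ with
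$$\ch M_b=\pm\,b(1\otimes e^{-v}).$$

(ii) These characters are linearly independent.

(iii) Every irreducible finite dimensional representation of $H_{1,k,c}(\G_N)$ is isomorphic to exactly one $M_b$.
\end{thm}

In other words, the irreducible characters are, up to sign, the canonical basis vectors of $\VV$ that lie in $\cF_N\otimes e^0$. Once $b$ is written in terms of monomials, (\ref{mon}) gives $\ch M_b$ and $\dim M_b$ as finite sums. The sign is determined by $\dim M_b>0$. By (ii), the composition factors of a finite dimensional $H$-module depend only on its restriction to $\G_N$.

\medskip
{\bf Example.} Let $c_\gamma=1$ for all $\gamma\ne1$, and $k=-2/N$. Then $\mu_0=-N$ and $\mu_j=0$ for $j\ne0$, so $\Pi=\{\epsilon_i\}$. Take $v=\delta$. In $V(\Lambda_v)$, the vectors whose degree contains $\epsilon_0$ exactly once form the adjoint representation of the finite dimensional Lie algebra with vertex set $I\setminus\{0\}$. Its zero weight space has the canonical basis $\pm E_{\epsilon_j}E_{\delta-\epsilon_j}(1\otimes e^{-\delta})$, $j\neq0$. By (\ref{mon}), for each $j\neq0$ we obtain an irreducible representation of dimension $N\delta_j|\Gamma|^{N-1}$.
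\medskip

We now return to the modules of \cite{EM}. Let $\alpha$ be a positive real root, and $Y$ the $\Gamma$-module with character $\sum\alpha_i\chi_i$. Let $W$ be the irreducible $S_N$-module whose diagram has $l$ rows of length $m$, and put $M=W\otimes Y^{\otimes N}$. The hyperplane of \cite{EM} is $\mu\cdot\alpha=l-m$. By \cite[Theorem 3.1]{EM}, $M$ extends to an irreducible $H$-module at a general point of it. By a result of Losev \cite[Proposition 2.4]{E}, the set of $(k,c)$ at which a given $\G_N$-module extends to $H$ is closed. So $M$ extends at every point of the hyperplane.

\begin{coro}\label{rect}
Let $\mu\cdot\alpha=l-m$.

(i) The composition multiplicities of any extension of $M$ are the absolute values of the coefficients of $E_\alpha^{(l)}(1\otimes e^{-l\alpha})$ in the canonical basis of $\VV$. There is at most one irreducible extension.

(ii) Suppose that $\alpha=\beta+\gamma$, where $\beta,\gamma$ are positive real roots and $\mu\cdot\beta$ is an integer in $[1-m,\,l-1]$. Then $M$ has no irreducible extension.

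(iii) Suppose that $\alpha$ has no such decomposition, and that there is no $j\ge1$ with $\alpha-j\delta>0$, $2j/k\in\Z$ and $|2j/k|<l+m$. Then $M$ has an irreducible extension.
\end{coro}

Parts (ii) and (iii) are invariant under $k\mapsto-k$, $l\leftrightarrow m$, so they hold for all $k\ne0$. They determine the irreducibility locus except at finitely many rational values of $k$. At those values the question is decided by (i), but we do not give a closed formula.

The rest of the paper contains the proofs.

\section{Proof of Theorem \ref{main}}

\subsection{From $D$-modules to $H$-modules}

For $v\in\N^I$, let $V=\bigoplus V_i$ have dimension vector $v$. Put $G=\prod GL(V_i)$ and $R=\bigoplus_{a\in Q}\Hom(V_{t(a)},V_{h(a)})$, and let $D$ be the algebra of differential operators on $R$. For $d\in\Z^I$, put $\det^d=\bigotimes(\det V_i)^{d_i}$. A $D$-module $L$ is \emph{$\mu$-equivariant} if it has a compatible algebraic action of $G$ whose differential is $\xi\mapsto\xi_R+\sum\mu_i\tr\,\xi_i$, where $\xi_R$ is the vector field defined by $\xi$. Since $G$ is connected, this action is unique and preserves all submodules. Following \cite{M2}, we consider the exact functor
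$$\Psi(L)=\big(L\otimes V^{\otimes N}\otimes{\det}^{-\langle\cdot,v\rangle}\big)^G,\qquad N=\langle v,v\rangle-\mu\cdot v .$$

We recall the action of $A_N(\mu)$ in our normalization. Represent $a\in Q$ by the matrix of coordinates on $\Hom(V_{t(a)},V_{h(a)})$, and $a^*$ by the transposed matrix of partial derivatives. These lie in $(D\otimes\End V)^G$, and $a_\ell,a^*_\ell$ act through the $\ell$-th factor of $V^{\otimes N}$. The commutation relations between different positions are immediate.

An element of the path algebra $\C\overline Q$ also defines a matrix of functions on $T^*R$. Let $\sigma:\C[T^*R]\to D$ be Weyl symmetrization. If $p,p'$ index a basis of $V_i$ and $\me_{pp'}$ are the matrix units, then
$$\sigma(w_{pp'})=-(\me_{p'p})_R+\tfrac12\big(\langle\epsilon_i,v\rangle-\langle v,\epsilon_i\rangle\big)\delta_{pp'}.$$
Therefore, for $u\in\Psi(L)$,
\begin{equation}\label{moment}
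\sigma(w_{pp'})u=\Big(\lambda_i\delta_{pp'}+\sum_\ell(\me_{p'p})_\ell\Big)u,\qquad\lambda_i=\mu_i-\tfrac12(\epsilon_i,v).
\end{equation}
On $V_i$ the ordered product $\sum[a,a^*]\in D\otimes\End V$ equals $\sigma(w)-v_i+\frac12(\epsilon_i,v)$. So (\ref{moment}) gives the first relation of (\ref{rel}). Note that $\lambda\cdot\delta=\mu\cdot\delta\neq0$.

\begin{prop}\label{simple}
If $L$ is simple, then $\Psi(L)$ is an irreducible $A_N(\mu)$-module or zero.
\end{prop}

\begin{proof}
The module $L\otimes V^{\otimes N}$ is simple over $D\otimes\End V^{\otimes N}$. Averaging over $G$ shows that $\Psi(L)$ is zero or simple over $\cA=(D\otimes\End V^{\otimes N})^G$. Give $\cA$ the Bernstein filtration, and let $\bar A\subset\End\,\Psi(L)$ be the image of $A_N(\mu)$. We prove by induction on $d$ that $\cA_{\le d}$ acts by elements of $\bar A$.

By classical invariant theory, $\mathrm{gr}\,\cA$ is generated by permutations, by paths placed in single factors, and by traces of closed paths. This settles $d=0$. For $d>0$ it remains to show that the linear map
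$$\Theta(P)=\sigma(\tr P)\bmod\bar A$$
vanishes on closed paths $P$ of length $d$.

Let $P$ be a combination of closed paths of length $e$, and expand $\sum\sigma(P_{p'p})\sigma(w_{pp'})$ by the Moyal formula. The leading term is $\sigma(\tr Pw)$. By equivariance of $P$, the Poisson bracket term is proportional to $\sum_i\sum_{p,p'}\sigma(P_{pp}-P_{p'p'})=0$, where $p,p'$ run over a basis of $V_i$. The remaining term lies in $\cA_{\le e-2}$. Also $\sigma(P)_\ell$ differs from the ordered product $P_\ell$ by an element of $\cA_{\le e-1}$. So (\ref{moment}) gives, as operators on $\Psi(L)$,
\begin{equation}\label{trace}
\sigma(\tr Pw)\equiv\sigma(\tr\,\lambda P)+\sum_\ell P_\ell\pmod{\cA_{\le e-1}}.
\end{equation}
Taking $e=d-2$, we see that $\Theta$ factors through the degree $d$ part of $HH_0(\C\overline Q/(w))$. Taking $e=d$, we see that $\Theta(\lambda P)=0$ whenever $Pw$ is a sum of commutators. It suffices to show that these elements $\lambda P$ span that space.

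Let $S=\Gamma\ltimes\C\langle x,y\rangle$. Choose a primitive idempotent $f_i\in\C\Gamma$ for each $\chi_i$, and put $f=\sum f_i$. By \cite[\S3]{CBH}, there is a graded isomorphism $\C\overline Q\cong fSf$ sending $e_i$ to $f_i$ and $w$ to $\sum\delta_if_i[x,y]$. As $SfS=S$, we may compute $HH_0$ in $S$ and in $\Gamma\ltimes\C[x,y]$. No $\gamma\neq1$ fixes a nonzero vector of $\C^2$, so $\gamma\,\C[x,y]_d$ consists of sums of commutators. Hence $HH_0(\Gamma\ltimes\C[x,y])_d=\C[x,y]^\Gamma_d$.

Take $z\in\C[x,y]_d^\Gamma$. Let $\tilde z\in\C\langle x,y\rangle$ be its symmetrization, and put $P=f\tilde z$. An element commuting with $\Gamma$ is congruent, modulo commutators, to its product with $\sum\delta_if_i$. So $Pw\equiv\tilde z[x,y]$. This is a sum of commutators, because $\tilde z$ is a combination of powers $u^d$ of linear forms and $u^d[u,u']=[u,u^du']$. Finally, the coefficient of $1$ in $f_i$ is $\delta_i/|\Gamma|$, so the class of $\lambda P$ is $(\lambda\cdot\delta)z/|\Gamma|$. Since $\lambda\cdot\delta\ne0$, these classes span.
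\end{proof}

\subsection{Twisted Lusztig sheaves}

Let $\cM_v=[R/G]$. Let $\cD_v$ be the bounded derived category of regular holonomic $D$-modules on $\cM_v$ twisted by $\bigotimes(\det V_i)^{\mu_i}$, defined as usual by finite dimensional approximations. Its heart consists of the regular holonomic $\mu$-equivariant $D$-modules. We denote functors as for constructible sheaves. Determinants are multiplicative in filtrations, so all the maps below respect the twists, and base change holds as usual.

By Kac's theorem, the dimension vector of an indecomposable representation of $Q$ is a positive root, and each positive real root $\beta$ comes from a unique indecomposable $J_\beta$.

\begin{lem}\label{clean}
(i) If an object of $\cD_v$ has a nonzero stalk or costalk at a representation $J$, then the dimension vectors of the indecomposable summands of $J$ are integral roots.

(ii) Let $\beta\in\Pi$. Restriction to the orbit of $J_\beta^{\oplus r}$ is an equivalence on $\cD_{r\beta}$. There is a unique simple $\mu$-equivariant $D$-module $L_{r\beta}$ for this dimension vector. It lies in $\cD_{r\beta}$, and $\Ext^*(L_{r\beta},L_{r\beta})=H^*(BGL_r)$.
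\end{lem}

\begin{proof}
The subgroup $\C^*$ that scales a summand of dimension vector $\gamma$ fixes $J$. It acts algebraically on the cohomology of the stalk and of the costalk, with weight $\mu\cdot\gamma$ modulo $\Z$. This proves (i).

By (i) and Lemma \ref{roots}(iii), objects of $\cD_{r\beta}$ have no stalks or costalks outside the orbit of $J_\beta^{\oplus r}$. So they are both the $!$-extensions and the $*$-extensions of their restrictions to it. The stabilizer is an extension of $GL_r$ by a unipotent group, and $\mu$ integrates to its character $\det^{\mu\cdot\beta}$. This proves (ii) within $\cD_{r\beta}$.

Now let $L$ be any simple $\mu$-equivariant module. Near a general point of its support, $L$ is the direct image of a coherent $D$-module on the support, and the latter is generically free over the structure sheaf. The argument for (i), applied to a general fibre, shows that the support is the closure of the same orbit. Hence $L=L_{r\beta}$.
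\end{proof}

For $\bv=(v_1,\dots,v_r)$ with $v_s\in\N^I$ and sum $v$, let $\cE_\bv$ be the stack of representations with a flag of subrepresentations whose successive quotients, starting from the bottom, have dimension vectors $v_1,\dots,v_r$. The forgetful map $\pi:\cE_\bv\to\cM_v$ is projective. The map $\kappa:\cE_\bv\to\prod\cM_{v_s}$ is a vector bundle modulo a unipotent group, of relative dimension $d(\bv)=-\sum_{s<s'}\langle v_{s'},v_s\rangle$. The functor $\Ind_\bv=\pi_!\kappa^*[d(\bv)]$ is transitive and has the left adjoint $\Res_\bv=\kappa_!\pi^*[d(\bv)]$. For a sequence $\bi=(\beta_1,\dots,\beta_r)$ in $\Pi$, put
$$L_\bi=\Ind_\bi(L_{\beta_1}\boxtimes\dots\boxtimes L_{\beta_r}).$$
The decomposition theorem and the relative hard Lefschetz theorem hold for simple regular holonomic modules \cite{Mo}. So $L_\bi$ is a direct sum of shifted simple modules, and $H^j(L_\bi)\cong H^{-j}(L_\bi)$.

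\begin{lem}\label{ext}
If $\bi$ and $\bj$ have the same sum, then
$$\sum_n\dim\Ext^n(L_\bi,L_\bj)\,q^n=(\theta_\bi,\theta_\bj).$$
Only degrees $n\equiv p(\bi)+p(\bj)\pmod2$ occur.
\end{lem}

\begin{proof}
We use Lusztig's Mackey argument. By base change, $\Res_\bj L_\bi$ is computed on the stack of representations with two flags. Stratify this stack by the matrix $\gamma=(\gamma_{st})$ of dimension vectors of the bigraded pieces. Its rows $\gamma_{s\bullet}$ sum to the entries of $\bi$, and its columns $\gamma_{\bullet t}$ to those of $\bj$.

The stratum of $\gamma$ maps to the fibre product of $\prod_s\cE_{\gamma_{s\bullet}}$ and $\prod_t\cE_{\gamma_{\bullet t}}$ over $\prod\cM_{\gamma_{st}}$. Choosing a splitting of both flags shows that this map forgets the matrix blocks from $(s',t')$ to $(s,t)$ with $s<s'$ and $t<t'$. It is thus a vector bundle modulo a unipotent group, of relative dimension $e=-\sum_{s<s',\,t<t'}\langle\gamma_{s't'},\gamma_{st}\rangle$. So $\Res_\bj L_\bi$ is an iterated extension of the objects
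$$\big(\boxtimes_t\Ind_{\gamma_{\bullet t}}\big)\big(\boxtimes_s\Res_{\gamma_{s\bullet}}L_{\beta_s}\big)[-n_\gamma],$$
where
$$n_\gamma=2e+\sum_sd(\gamma_{s\bullet})+\sum_td(\gamma_{\bullet t})-d(\bi)-d(\bj)=\sum_{s<s',\,t>t'}(\gamma_{st},\gamma_{s't'}).$$

By the argument of Lemma \ref{clean}(i), such an object vanishes unless each $\gamma_{st}$ is a sum of positive integral roots. By the definition of $\Pi$, each row and each column of $\gamma$ then has exactly one nonzero entry. So $\gamma$ is given by a permutation $g$ with $g\bi=\bj$. By adjunction and Lemma \ref{clean}(ii), it contributes $q^{-n_\gamma}(1-q^2)^{-r}$. Since $n_\gamma\equiv p(\bi)+p(\bj)\pmod 2$ for all $g$, the long exact sequences split, and we obtain (\ref{form}).
\end{proof}

\begin{prop}\label{canon}
For each $b\in\B$ of degree $v$ there are a simple module $L_b\in\cD_v$, occurring in some $L_\bi$, and a sign $\varepsilon_b$, with the following property. If $E_\bi=\sum_bm_{\bi b}\,b$ in $U^+$, then
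$$\sum_j(-1)^j[H^j(L_\bi)]=(-1)^{p(\bi)}\sum_bm_{\bi b}\,\varepsilon_b[L_b].$$
\end{prop}

\begin{proof}
Let $\mathcal K$ be the free $\Z[q^{\pm1}]$-module on the simple modules occurring in the $L_\bi$ of degree $v$. Give it the bar involution fixing these modules, and the bilinear form
$$(L,L')=\sum_n\dim\Ext^n(L,L')q^n\in\delta_{LL'}+q\Z[[q]].$$
A nonzero $x\in\mathcal K\otimes\Q(q)$ has $(x,x)\ne0$, since the lowest coefficient is a sum of squares.

Put $\varphi(\theta_\bi)=\sum_jq^j[H^j(L_\bi)]$. This element is bar invariant, so by Lemma \ref{ext} the map $\varphi$ preserves the forms. It therefore kills the radical and is defined on the degree $v$ part of $\mathbf f$. By Lemma \ref{clean}(ii), $\varphi(\theta_\beta^r)=h(q)[L_{r\beta}]$ with $h\in\N[q^{\pm1}]$. We have
$$(\theta_\beta^{(r)},\theta_\beta^{(r)})=\prod_{s=1}^r(1-q^{2s})^{-1}=(L_{r\beta},L_{r\beta}),$$
so $h$ is the quantum factorial of $r$. By transitivity of induction, $\varphi$ takes monomials in divided powers into $\mathcal K$.

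Thus $\varphi(b)=\sum c_L[L]$ with bar invariant $c_L\in\Z[q^{\pm1}]$, and $(\varphi(b),\varphi(b))\in1+q\Z[[q]]$. Looking at the lowest term, we find that no $c_L$ has negative powers of $q$ and that $\sum c_L(0)^2=1$. Hence $\varphi(b)=\pm[L_b]$ for a simple module $L_b$. Setting $q=1$ gives $\sum_j[H^j(L_\bi)]=\sum_bm_{\bi b}\varphi(b)$.

Finally, if $L$ occurs in $H^j(L_\bi)$ and in $H^{j'}(L_\bj)$, then $\Ext^{j'-j}(L_\bi,L_\bj)\neq0$. By Lemma \ref{ext}, $j+p(\bi)$ modulo $2$ depends only on $L$. This gives the signs.
\end{proof}

\subsection{Computation of the characters}

For a $\mu$-equivariant module $L$ and a finite dimensional $G$-module $T$, put $\tau_L(T)=\dim(L\otimes T)^G$.

\begin{lem}\label{one}
For $\beta\in\Pi$ we have $\tau_{L_\beta}(T)=\CT\,z^{\mu\cdot\beta}\tr_T(z)$, where $z\in G$ is a scalar.
\end{lem}

\begin{proof}
We use induction on the height of $\beta$, for all $\mu$ and all orientations at once. The case $\beta=\epsilon_i$ is clear. Otherwise choose $i$ with $(\beta,\epsilon_i)>0$. Then $\mu_i\notin\Z$ by Lemma \ref{roots}(i). So $\beta'=s_i\beta$ belongs to the set $\Pi$ of the parameter $\mu'=\mu\circ s_i$.

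The Fourier transform reversing an arrow is a $G$-equivariant isomorphism of Weyl algebras. It changes $\xi_R$ by the differential of a character of $G$ that is trivial on scalars. By the uniqueness in Lemma \ref{clean}(ii), the assertion is therefore independent of the orientation. We make $i$ a sink.

Put $V_\oplus=\bigoplus_{h(a)=i}V_{t(a)}$, and let $\mathcal Y\subset\cM_\beta$ be the open substack where $V_\oplus\to V_i$ is onto. The exact sequence
$$0\to V_i'\to V_\oplus\to V_i\to0$$
identifies $\mathcal Y$ with an open substack of $\cM_{\beta'}$, for the quiver with the arrows at $i$ reversed. This is the Bernstein--Gelfand--Ponomarev reflection. It takes $J_\beta$ to $J_{\beta'}$ and the twist $\mu$ to $\mu'$, so $L_\beta$ and $L_{\beta'}$ agree on $\mathcal Y$. By Lemma \ref{clean}(ii), each is the derived direct image of its restriction to $\mathcal Y$. Thus $(L_\beta\otimes T)^G=R\Gamma(\mathcal Y,L_\beta\otimes T)$, and likewise for $L_{\beta'}$ and modules over its group $G'$.

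We may assume that $T$ is irreducible. Then it is the tensor product of a Schur functor of $V_i$, a power of $\det V_i=\det V_\oplus\otimes(\det V_i')^{-1}$, and a module over the other factors of $G$. The Schur complex of $V_i'\to V_\oplus$ gives a finite resolution of $T$ on $\mathcal Y$ by bundles coming from $G'$-modules. Scalars act on all of them with the same weight as on $T$, and $\mu'\cdot\beta'=\mu\cdot\beta$. Taking Euler characteristics completes the induction.
\end{proof}

\begin{prop}\label{char}
Let $b\in\B$ have degree $v$, with $\langle v,v\rangle-\mu\cdot v=N$. Then $\Psi(L_b)$ is finite dimensional, and $\ch\Psi(L_b)=\pm b(1\otimes e^{-v})$.
\end{prop}

\begin{proof}
Fix $\bi$ with sum $v$, and split $V$ into blocks of dimension vectors $\beta_1,\dots,\beta_r$. Let $P\subset G$ be the stabilizer of the resulting flag, with Levi subgroup $G_\bi$ and nilradical $\gn$. Write $R=R^+\oplus R^0\oplus R^-$, where $R^0$ is block diagonal and $R^+\oplus R^0$ preserves the flag. Let $z\in G_\bi$ act by $z_s$ on the $s$-th block. All weights of $z$ on $\gn^*$, $(R^+)^*$ and $R^-$ have the form $z_{s'}/z_s$ with $s<s'$.

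Pull $\boxtimes L_{\beta_s}$ back to $R^+\oplus R^0$ and push it forward to $R$. This gives a $\mu$-equivariant module $K$ for the group $P$. As a $G_\bi$-module,
$$K=(\boxtimes L_{\beta_s})\otimes\Sym\,(R^+)^*\otimes\Sym\,R^-\otimes\det R^- .$$
The complex $L_\bi$ is the direct image of the induced module along $G\times_PR=G/P\times R\to R$. It is computed by the cohomology of the relative de Rham complex, shifted by $\dim\gn$. The $n$-th term of that complex is induced from $\wedge^n\gn\otimes K$. After tensoring with $T$ and taking $G$-invariants, its cohomology on $G/P$ becomes $H^*(P,\wedge^n\gn\otimes K\otimes T)$. This is computed by the complex
$$\big(\wedge^\bullet\gn^*\otimes\wedge^n\gn\otimes K\otimes T\big)^{G_\bi}.$$
The element $z$ acts on $\boxtimes L_{\beta_s}$ by $\prod z_s^{\mu\cdot\beta_s}$, so only finitely many symmetric powers contribute. By Lemma \ref{one}, the complex is finite dimensional. Hence each $\tau_{H^j(L_\bi)}(T)$ is finite, and so is $\dim\Psi(L_b)$.

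Write $\wedge_{-1}=\sum(-1)^n\wedge^n$, so that $(-1)^{\dim\gn}\wedge_{-1}\gn=\det\gn\otimes\wedge_{-1}\gn^*$. For a pair $s<s'$, the weight $z_{s'}/z_s$ occurs $\beta_s\cdot\beta_{s'}$ times in $\gn^*$. It occurs $\beta_s\cdot\beta_{s'}-\langle\beta_s,\beta_{s'}\rangle$ times in $R^-$, and $\beta_s\cdot\beta_{s'}-\langle\beta_{s'},\beta_s\rangle$ times in $(R^+)^*$. Lemma \ref{one} now gives
$$\sum_j(-1)^j\tau_{H^j(L_\bi)}(T)=\CT\Big[\prod_sz_s^{\mu\cdot\beta_s}\prod_{s<s'}\Big(\frac{z_s}{z_{s'}}\Big)^{\langle\beta_s,\beta_{s'}\rangle}\Big(1-\frac{z_{s'}}{z_s}\Big)^{(\beta_s,\beta_{s'})}\tr_T(z)\Big].$$

By Schur--Weyl duality, the coefficient of $\prod s_{\rho_i}(X_i)$ in $\ch\Psi(L)$ is $\tau_L(T)$ for $T=\det^{-\langle\cdot,v\rangle}\otimes\bigotimes S_{\rho_i}V_i$. By the Cauchy identity, summing over $(\rho_i)$ replaces $\tr_T(z)$ with
$$\prod_sz_s^{-\langle\beta_s,v\rangle}\exp\sum_{s,n}\frac{p_n(\beta_s)z_s^n}{n}.$$
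The exponent of $z_s$ in the monomial factor becomes $\mu\cdot\beta_s-1-\sum_{s'<s}(\beta_s,\beta_{s'})$. Therefore
$$\sum_j(-1)^j\,\ch\Psi(H^j(L_\bi))=\Phi_\bi.$$
By (\ref{mon}) and Proposition \ref{canon}, the linear maps $b\mapsto\varepsilon_b\,\ch\Psi(L_b)$ and $b\mapsto(-1)^{\langle v,v\rangle}b(1\otimes e^{-v})$ agree on all monomials of degree $v$. So they are equal.
\end{proof}

\subsection{The count and the proof of Theorem \ref{main}}

For admissible $b$, let $M_b$ be the $H$-module corresponding to $\Psi(L_b)$. By Proposition \ref{char} and Lemma \ref{direct}, the characters of these modules are as stated and are linearly independent. In particular $M_b\neq0$, so $M_b$ is irreducible by Proposition \ref{simple}. This proves (i) and (ii).

For (iii) we use Etingof's counting conjecture. It is proved in \cite[Theorem 1.2]{BL}, combined with the derived equivalences of \cite{GL} as explained in \cite{BL}. Let $\widehat{\mathfrak g}$ be the affine Lie algebra of $Q$, and $\omega_0$ the highest weight of its basic representation. Write elements of $\Z^I$ as $x+n\delta$ with $x_0=0$, and put
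$$\Omega=\{x+n\delta:\ \tfrac k2(\mu\cdot x+n)\in\Z\}.$$

\begin{thm}[Bezrukavnikov--Losev]\label{count}
Let $\ga'\subset\widehat{\mathfrak g}$ be generated by the Cartan subalgebra and the root vectors of the real roots in $\Omega$. Consider the $\ga'$-submodule of the basic representation generated by all extremal weight vectors. The dimension of its weight space of weight $\omega_0-N\delta$ is the number of irreducible finite dimensional $H$-modules.
\end{thm}

It remains to bound this dimension by the number of admissible elements. Since $\mu\cdot\delta=2/k$, the map
$$\iota:\{v\in\Z^I:\mu\cdot v\in\Z\}\to\Omega,\qquad v=x+j\delta\ \mapsto\ x-(\mu\cdot v)\delta,$$
is an isomorphism of lattices preserving $(\,,)$. By Lemma \ref{roots}, the root vectors of $\pm\iota(\beta)$, $\beta\in\Pi$, define an integrable action of $\ga$. Together with the Cartan subalgebra they generate $\ga'$.

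The extremal weights are the elements of $\omega_0+\Z^I$ of square length zero. Only those of the form $\omega_0-N\delta+\iota(v)$ can contribute to our weight space. Such a weight has square length $2(\langle v,v\rangle-\mu\cdot v-N)$, and its pairing with $\iota(\beta)$ is $\Lambda_v(\beta)$.

Suppose $\ga$ has an affine component. Its null root maps to an integral root $j\delta$ with $j>0$. Then $k$ is rational, hence negative, and the level $-\mu\cdot j\delta$ of $\Lambda_v$ on this component is positive. So in all cases $\Lambda_v$ can be made dominant by the Weyl group of $\ga$. This does not change the submodule generated by the extremal vector.

For dominant $v$, the extremal vector is a highest weight vector for $\ga$, because adding $\iota(\beta)$ to its weight makes the square length positive. It therefore generates the irreducible $\ga$-module of highest weight $\Lambda_v$. The part of this module of weight $\omega_0-N\delta$ is spanned by the vectors given by the elements of $\B(\Lambda_v)$ of degree $v$. Summing over the dominant $v$ with $\langle v,v\rangle-\mu\cdot v=N$ gives the required bound. The $M_b$ are pairwise non-isomorphic by (ii), so they exhaust the irreducible finite dimensional modules. The theorem is proved. \qed

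\subsection{Proof of Corollary \ref{rect}}

Put $u=1\otimes e^{-l\alpha}$ and $\xi=E_\alpha^{(l)}u$. Formula (\ref{mon}) gives
$$\xi=\pm\frac1{l!}\,\CT\Big[\prod_{s=1}^lz_s^{-m}\prod_{s\ne s'}\Big(1-\frac{z_s}{z_{s'}}\Big)\exp\sum_{s,n}\frac{p_n(\alpha)z_s^n}{n}\Big].$$
By the Cauchy identity and the Weyl integration formula for $GL_l$, this is $\pm s_{(m^l)}$ evaluated at $p_n=p_n(\alpha)$. That is, $\xi=\pm\ch M$. Now (i) follows from Theorem \ref{main}.

To prove (ii), put $n=\mu\cdot\beta$ and consider the affine space of parameters with $\mu\cdot\alpha=l-m$ and $\mu\cdot\beta=n$. At a very general point of it, $\Pi=\{\beta,\gamma\}$ and $\ga=\mathfrak{sl}_3$. The vector $u$ generates $V(\Lambda)$ with $\Lambda=(l-n,\,m+n)$, and
$$E_\alpha^{(l)}=\pm\sum_{s=0}^l(-1)^sE_\beta^{(s)}E_\gamma^{(l)}E_\beta^{(l-s)}.$$
The monomials on the right are exactly the elements of $\B$ of degree $l\alpha$ (\cite[14.5.4]{Lu}). So the length of $M$ is the dimension of the corresponding weight space of $V(\Lambda)$, namely $1+\min(l,m,l-n,m+n)\geq2$. By (\ref{mon}), the characters of the composition factors do not depend on the very general point. By Losev's closedness result, they are characters of $H$-modules at every point of our affine space. By Theorem \ref{main}(ii), $\ch M$ is nowhere an irreducible character. This proves (ii).

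For (iii), let $\eta(\beta)=\mu\cdot\beta-l(\alpha,\beta)$ be the weight of $u$, and put $\beta^*=-s_\alpha\beta$. Call $\beta\in\Delta^+\setminus\{\alpha\}$ an \emph{obstruction} if
$$\beta^*>0,\qquad\eta(\beta)<0,\qquad\eta(\beta^*)<0 .$$
An obstruction has $(\alpha,\beta)\in\{1,2\}$. In the first case $\alpha=\beta+\beta^*$, and the inequalities say that $1-m\le\mu\cdot\beta\le l-1$. In the second case $\{\beta,\beta^*\}=\{\alpha\pm j\delta\}$, and they say that $|2j/k|<l+m$. So the hypothesis means that there is no obstruction. We show by induction on the height of $\alpha$ that $\pm\xi$ is then a canonical basis vector of $\VV$.

If $\alpha\in\Pi$, then $E_\alpha^{(l)}\in\B$. By Propositions \ref{simple} and \ref{char}, which do not require dominance, $\pm\xi$ is an irreducible character. So the claim follows from Theorem \ref{main}.

Otherwise choose $\beta\in\Pi$ with $(\alpha,\beta)>0$. Then $\alpha'=s_\beta\alpha$ is positive and of smaller height. The operator $\exp(E_\beta)\exp(-F_\beta)\exp(E_\beta)$ conjugates $E_\alpha$ to $\pm E_{\alpha'}$, as usual for lattice vertex operators \cite{FK}. It takes $\xi$ to
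$$\xi'=\pm E_{\alpha'}^{(l)}(1\otimes e^{x-l\alpha'}),\qquad x=-(\mu\cdot\beta)\beta .$$
The map $f\otimes e^y\mapsto(-1)^{\langle y,x\rangle}f\otimes e^{y+x}$ identifies the module $\FF$ for the parameter $\mu\circ s_\beta$ with that for $\mu$. Under it, $\pm\xi'$ is the vector attached to $\alpha'$ and $\mu\circ s_\beta$. An obstruction $\gamma$ for this pair has $\gamma\neq\beta$ and $-s_{\alpha'}\gamma\ne\beta$, since $(\alpha',\beta)<0$. By Lemma \ref{roots}(ii), $s_\beta\gamma$ would then be an obstruction for $\alpha$ and $\mu$. So by induction $\pm\xi'$ is a canonical basis vector.

By the proof of Lemma \ref{roots}, either $\beta^*=\alpha-\beta$ or $\beta^*=\alpha+j\delta$ with $j>0$, so $\beta^*>0$. Since $\beta$ is not an obstruction, $\eta(\beta)\geq0$ or $\eta(\beta^*)\ge0$. In the first case $E_\beta$ kills $u$ by (\ref{deg}) and commutes with $E_\alpha$, so $E_\beta\xi=0$. In the second case we write $\xi=\pm F_\alpha^{(m)}(1\otimes e^{m\alpha})$ and get $F_\beta\xi=0$ in the same way.

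Suppose $E_\beta\xi=0$; the other case is symmetric. Put $r=\mu\cdot\beta\geq0$. After adjusting signs, $\xi'$ is a canonical basis vector, $\xi=E_\beta^{(r)}\xi'$ and $\xi'=F_\beta^{(r)}\xi$. So $\xi$ is a combination of canonical basis vectors with coefficients in $\N$. The operator $F_\beta^{(r)}$ has entries in $\N$ and is injective on vectors of $H_\beta$-weight $r$. Hence $\xi$ is a single canonical basis vector. This proves (iii). \qed

\end{document}
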